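\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\cP}{\mathcal{P}_2}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\Large\bf Diffusion phenomenon for abstract nonlinear hyperbolic equations
and Darcy's law for the damped Euler equations}
\end{center}

\begin{quote}
{\footnotesize {\bf Abstract.}
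We prove the diffusion phenomenon for equations of the form
$\ep u''+u'+\nabla\Phi(u)=0$, where $\Phi$ is a convex, possibly nonsmooth,
potential on a metric space. For data of finite slope, solutions stay within
distance $O(\ep)$ of the gradient flow of $\Phi$ for all time. If $\Phi$ has a
minimizer, their deviation from the gradient flow after time $t$ is $O(1/t)$.
Both rates are optimal, and the constants are absolute.
We then show that the theory applies, in the Wasserstein space, to all weak
solutions of the damped compressible Euler equations which have finite mass and
second moment and satisfy the energy inequality. This holds in every dimension
and for every adiabatic exponent, with no assumption on size, shocks or vacuum.
We obtain Darcy's law with the optimal rate, uniformly in time, and
$L^1$-convergence to the Barenblatt solution with the optimal rate, together
with the second term of the asymptotic expansion.}
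\end{quote}

\section{Introduction}

Let $(X,d)$ be a metric space, and let $\Phi:X\to(-\infty,\infty]$ be a lower
semicontinuous function whose domain $D(\Phi)=\{\Phi<\infty\}$ is dense.
Our subject is the relation between the abstract hyperbolic equation
\begin{equation}\label{ADW}
\ep u''(t)+u'(t)+\nabla\Phi(u(t))=0,\quad t>0,\qquad u(0)=u_0,
\end{equation}
where $\ep>0$, and the parabolic equation
\begin{equation}\label{AH}
v'(t)+\nabla\Phi(v(t))=0,\quad t>0.
\end{equation}
The meaning of both equations in a metric space is explained below.

If $X$ is a Hilbert space, $A$ is a nonnegative selfadjoint operator,
$\Phi(u)=\frac12\|A^{1/2}u\|^2$ and $\ep=1$, then \eqref{ADW} is the equation
$u''+Au+u'=0$ of Ikehata--Nishihara \cite{IN}. Confirming their conjecture,
Chill--Haraux \cite{CH} proved the optimal estimate
\begin{equation}\label{CH}
\|u(t)-e^{-tA}(u_0+u'(0))\|\leq C(1+t)^{-1},
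\end{equation}
and Sobajima \cite{So} constructed asymptotic profiles of every order.
The limit $\ep\to0$ goes back to Kisy\'nski \cite{Ki}.
Noncommuting coefficients are treated by Radu--Todorova--Yordanov \cite{RTY}
and Nishiyama \cite{Ny}, and Banach spaces by Kr\'ol--Latushkin--Tomilov
\cite{KLT}. These theories are linear.

The diffusion phenomenon itself, however, originates in a quasilinear problem
(Hsiao--Liu \cite{HL}), namely the flow of a gas through a porous medium:
\begin{equation}\label{Euler}
\begin{cases}
\pa_t\rho+\dv(\rho w)=0, &(x,t)\in\R^N\times(0,\infty),\\
\ep\big(\pa_t(\rho w)+\dv(\rho w\otimes w)\big)+\nabla\rho^\gamma+\rho w=0,
&(x,t)\in\R^N\times(0,\infty),\\
(\rho,\rho w)(0)=(\rho_0,\rho_0w_0).
\end{cases}
\end{equation}
Here $\gamma>1$. Darcy's law $\rho w=-\nabla\rho^\gamma$ is expected to hold for
small $\ep$ and for large $t$. It leads to the porous medium equation
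\begin{equation}\label{PME}
\pa_t\sigma=\Delta\sigma^\gamma .
\end{equation}

For small $\ep$, convergence of entropy solutions was proved for $N=1$ by
Marcati--Milani \cite{MM}, by compensated compactness and without a rate.
Lattanzio--Tzavaras \cite{LT} obtained rates for weak solutions in several
dimensions, provided that the limit is smooth and stays away from vacuum.
For small regular perturbations of a positive constant state, see
Crin-Barat--Danchin \cite{CD}. Carrillo--Choi--Tse \cite{CCT} used the
Wasserstein distance to study equilibration and the overdamped limit of
sufficiently regular solutions in the presence of confinement or interaction
forces.

For large $t$ and finite mass, Liu \cite{Liu} found special solutions of
\eqref{Euler} which approach the Barenblatt solution of \eqref{PME}, and this
behavior has been expected of general solutions since then. For bounded entropy
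solutions with $N=1$, convergence was proved by Huang--Marcati--Pan \cite{HMP}.
Huang--Pan--Wang \cite{HPW} obtained $L^1$-convergence with every rate
$t^{-\kappa}$, $\kappa<\frac1{4(\gamma+1)}$, when $1<\gamma<3$; see
Geng--Huang \cite{GH} for an improvement. These rates are slower than the rate
$t^{-1/(\gamma+1)}$ of \eqref{PME} itself. Small smooth perturbations of the
Barenblatt solution were treated by Luo--Zeng \cite{LZ} and, under spherical
symmetry, by Zeng \cite{Ze}. To our knowledge, the optimal rate for general weak
solutions was not known in either of the two limits.

Our aim is an abstract theory of the diffusion phenomenon in which linearity is
replaced by convexity, which loses nothing in the rates, and which is wide enough
to settle both problems for \eqref{Euler}.

Convexity enters through the following standing assumption.
\begin{itemize}
\item[\bf (A)] There is a semigroup $(S_t)_{t\geq0}$ of nonexpansive maps of $X$,
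with continuous orbits, such that for all $x\in X$, $z\in D(\Phi)$ and $t>0$,
\begin{equation}\label{EVI}
\tfrac12d(S_tx,z)^2-\tfrac12d(x,z)^2\leq t\big(\Phi(z)-\Phi(S_tx)\big).
\end{equation}
\end{itemize}
This is the usual metric formulation of \eqref{AH}; see
Ambrosio--Gigli--Savar\'e \cite{AGS}. It holds for every proper, convex, lower
semicontinuous function on a Hilbert space, with $X=\overline{D(\Phi)}$
(Brezis \cite{Br}). The slope of $\Phi$ at $x\in D(\Phi)$ is
\[
|\nabla\Phi|(x)=\sup_{z\neq x}\frac{(\Phi(x)-\Phi(z))_+}{d(x,z)}\in[0,\infty].
\]
In the next definition, $K$ plays the role of $\|u'\|^2$.

\begin{definition}\label{def:sol}
A \emph{solution of \eqref{ADW}} is a curve $u:[0,\infty)\to D(\Phi)$ with
$u(0)=u_0$, together with a measurable function $K:[0,\infty)\to[0,\infty)$,
such that the following hold with $E(t)=\frac\ep2K(t)+\Phi(u(t))$.
\begin{itemize}
\item[\bf (i)] $d(u(s),u(t))\leq\int_s^t\sqrt{K(r)}\,dr$ for $0\leq s\leq t$.
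\item[\bf (ii)] $E(t)+\int_s^tK(r)\,dr\leq E(s)$ for $0\leq s\leq t$.
\item[\bf (iii)] For every $z\in D(\Phi)$, the function
$h_z(t)=\frac12d(u(t),z)^2$ satisfies
\begin{equation}\label{EVI2}
\ep h_z''+h_z'\leq\ep K+\Phi(z)-\Phi(u)\quad\text{in }\mathcal D'(0,\infty).
\end{equation}
\end{itemize}
\end{definition}

Our two abstract results are the following.

\begin{theorem}\label{thm:1}
Every solution of \eqref{ADW} satisfies
\begin{align}
\sup_{t\geq0}d(u(t),S_tu_0)&\leq4\ep\Big(\sqrt{K(0)}+|\nabla\Phi|(u_0)\Big),
\label{main1}\\
\sup_{t\geq0}d(u(t),S_tu_0)&\leq6\sqrt{\ep\,(E(0)-\inf\Phi)}.\label{main2}
\end{align}
\end{theorem}

\begin{theorem}\label{thm:2}
Let $\ep=1$ and $\inf\Phi=0$. For a solution of \eqref{ADW} put
\[
\delta(s)=\sup_{t\geq0}d\big(u(s+t),S_tu(s)\big).
\]
Then $E(s)\to0$ as $s\to\infty$, and $\delta(s)\leq C\sqrt{E(s/2)/s}$ for $s>0$.
If $\Phi(z)=0$ for some $z\in X$, then
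\begin{equation}\label{main3}
\delta(s)\leq\frac{C}{1+s}\Big(d(u_0,z)+\sqrt{E(0)}\Big),\qquad s\geq0.
\end{equation}
Here $C$ is an absolute constant.
\end{theorem}

\begin{remark}
Let $\Phi$ be convex and lower semicontinuous on a Hilbert space $H$. Suppose
that $D(\Phi)=V$ is a densely embedded Banach space on which $\Phi$ is $C^1$.
If $u\in L^\infty_{\rm loc}(V)$, $u'\in L^\infty_{\rm loc}(H)$,
$u''\in L^1_{\rm loc}(V^*)$ and \eqref{ADW} holds in $V^*$, then
\[
\ep h_z''+h_z'=\ep\|u'\|^2+\langle\Phi'(u),z-u\rangle,
\]
and \eqref{EVI2} follows from convexity. This use of $h_z$ is familiar from the
work of Alvarez \cite{Al}. Hence every weak solution which satisfies the energy
inequality is covered. Examples are $\ep u''+Au+u'=0$ and the quasilinear
equation $\ep\pa_t^2u+\pa_tu=\dv(|\nabla u|^{q-2}\nabla u)$, $q>1$, with data
of any size.
\end{remark}

\begin{remark}
Estimate \eqref{main3} is a nonlinear counterpart of \eqref{CH}. The parabolic
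flow is started from $u(s)$, since the choice $u_0+u'(0)$ in \eqref{CH} relies
on linearity. The rate is optimal. Indeed, let $X=\R$, $s\geq1$, $\kappa=1/s$
and $\Phi(x)=\frac12(\kappa-\kappa^2)x^2$. Then $u(t)=e^{-\kappa t}$ is a
solution with $E(0)\leq\frac12$, and the choice $t=s$ gives
$\delta(s)\geq e^{-2}/s$. The example $\Phi=0$ shows that \eqref{main1} and
\eqref{main2} are optimal up to the numerical constants. They have the same form
as the optimal error estimates for the implicit Euler scheme
(Rulla \cite{Ru}, Nochetto--Savar\'e--Verdi \cite{NSV}).
\end{remark}

We turn to \eqref{Euler}. Let $\cP$ be the set of probability measures $\mu$ on
$\R^N$ with $M(\mu)=\int|x|^2d\mu<\infty$. It carries the Wasserstein distance
\[
W_2(\mu,\nu)^2=\min_\pi\int|x-y|^2\,d\pi(x,y),
\]
where $\pi$ runs over the measures with marginals $\mu$ and $\nu$. We identify
densities with measures and put
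\begin{equation}\label{internal}
\Phi(\mu)=\frac1{\gamma-1}\int_{\R^N}\mu^\gamma\,dx,
\end{equation}
with $\Phi(\mu)=\infty$ if $\mu\notin L^\gamma$. Then {\bf (A)} holds on
$(\cP,W_2)$, and $S_t$ is the solution operator of \eqref{PME}
(Otto \cite{Ot}, \cite{AGS}). The total mass can be normalized by scaling, so we
assume that
\[
\rho_0\in\cP\cap L^\gamma(\R^N),\qquad\rho_0|w_0|^2\in L^1(\R^N).
\]

\begin{definition}\label{def:Euler}
A pair $(\rho,w)$ with $\rho\geq0$ and
$\rho,\rho^\gamma,\rho|w|^2\in L^\infty_{\rm loc}([0,\infty);L^1(\R^N))$
is a \emph{finite energy solution} if it satisfies \eqref{Euler}, including the
initial condition, in the sense of distributions, and if the functions
\[
K(t)=\int_{\R^N}\rho|w|^2\,dx,\qquad E(t)=\frac\ep2K(t)+\Phi(\rho(t))
\]
satisfy $E(t)+\int_s^tK\,dr\leq E(s)$ for all $0\leq s<t$ outside a null subset
of $(0,\infty)$. At $t=0$, $K$ and $E$ are computed from $(\rho_0,w_0)$.
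\end{definition}

We always use the weakly continuous representative of $t\mapsto\rho(t)$.

\begin{theorem}\label{thm:3}
Let $N\geq1$ and $\gamma>1$. The density of every finite energy solution of
\eqref{Euler} is a solution of \eqref{ADW} in $(\cP,W_2)$, with $\Phi$ given by
\eqref{internal}. In particular,
$\sup_{t\geq0}W_2(\rho(t),S_t\rho_0)\leq6\sqrt{\ep E(0)}$, and if
$\rho_0^\gamma\in W^{1,1}(\R^N)$, then
\begin{equation}\label{Darcy}
\sup_{t\geq0}W_2(\rho(t),S_t\rho_0)\leq4\ep\left[
\Big(\int\rho_0|w_0|^2dx\Big)^{1/2}
+\Big(\int_{\{\rho_0>0\}}\frac{|\nabla\rho_0^\gamma|^2}{\rho_0}\,dx\Big)^{1/2}\right].
\end{equation}
Moreover, for any family $(\rho_\ep,w_\ep)$ of finite energy solutions with the
same data, $\rho_\ep(t)\to S_t\rho_0$ in $L^\gamma(\R^N)$ as $\ep\to0$, for every
$t\geq0$.
\end{theorem}

The Barenblatt solution of mass one is $B(x,t)=t^{-N\beta}b(t^{-\beta}x)$, where
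\begin{equation}\label{Bar}
n=N(\gamma-1),\qquad\beta=\frac1{n+2},\qquad
\frac{\gamma}{\gamma-1}b(y)^{\gamma-1}=\frac\beta2(L^2-|y|^2)_+,
\end{equation}
and $L>0$ is fixed by $\int b\,dy=1$.

\begin{theorem}\label{thm:4}
Let $N\geq1$, $\gamma>1$ and $\ep=1$. Let $(\rho,w)$ be a finite energy solution
of \eqref{Euler}, and put
\[
x_*=\int_{\R^N}(x+w_0)\rho_0\,dx.
\]
Then, as $t\to\infty$,
\begin{gather}
W_2\big(\rho(t),B(\cdot-x_*,t)\big)\to0,\label{B1}\\
\big\|\rho(t)-B(t)+x_*\cdot\nabla B(t)\big\|_{L^1(\R^N)}=o(t^{-\beta}),\label{B2}\\
\int_t^\infty\!\!\int_{\R^N}\rho\,\Big|w-\frac{\beta(x-x_*)}{s}\Big|^2dx\,ds
=o(t^{-1}).\label{B3}
\end{gather}
In particular, $t^\beta\|\rho(t)-B(t)\|_{L^1}\to\|x_*\cdot\nabla b\|_{L^1}$.
\end{theorem}

\begin{remark}
The rate $t^{-\beta}$, which is $t^{-1/(\gamma+1)}$ for $N=1$, is therefore exact
whenever $x_*\neq0$. The vector $x_*$ is the analogue of $u_0+u'(0)$ in
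\eqref{CH}. The order $\ep$ in \eqref{Darcy} is exact whenever
$\int\rho_0w_0\,dx\neq0$, because the barycenters of $\rho(t)$ and $S_t\rho_0$
differ by $\ep(1-e^{-t/\ep})\int\rho_0w_0\,dx$. The right-hand side of
\eqref{Darcy} is finite if, for instance, $\rho_0^{\gamma-1}$ is Lipschitz
continuous with compact support. This includes the physical vacuum.
\end{remark}

\begin{remark}
We do not prove existence of solutions. For $N=1$, the entropy solutions with
bounded density and velocity considered in \cite{HMP,HPW} are finite energy
solutions when $\rho_0\in\cP$, as one sees by integrating the entropy inequality
for the mechanical energy. For $N\geq2$, global existence for arbitrary data is
a separate and well-known problem, and uniqueness is not expected.
Theorems \ref{thm:3} and \ref{thm:4} apply to every finite energy solution,
however it is constructed.
\end{remark}

Two observations underlie the proofs. First, integrating \eqref{EVI2} once with
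$z$ fixed gives an inequality of the type \eqref{EVI}, in which $\Phi(u(t))$ is
replaced by an average of $\Phi(u)-\ep K$ over the recent past. When this is
compared with \eqref{EVI}, the error caused by the delay and the error caused by
$K$ cancel, by the energy inequality. Only the contribution of the initial layer
remains. Second, \eqref{EVI2} holds for all weak solutions of \eqref{Euler}.
For regular solutions, an inequality of this kind is the basis of \cite{CCT}.
To remove the regularity we mollify the equations. This creates an additional
stress tensor, but the tensor is nonnegative, so its divergence has a favorable
sign when tested against an optimal transport map. (The duality between
nonnegative stresses and monotone maps appears in Cavalletti--Westdickenberg
\cite{CW}.)

Section 2 contains the first order inequality and the decay of the energy.
Theorems \ref{thm:1} and \ref{thm:2} are proved in Section 3,
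Theorem \ref{thm:3} in Section 4, and Theorem \ref{thm:4} in Section 5.

\section{Preliminary results for solutions of the abstract equation}

The substitution
\begin{equation}\label{scaling}
\tilde u(t)=u(\ep t),\quad\tilde K(t)=\ep^2K(\ep t),\quad
\tilde\Phi=\ep\Phi,\quad\tilde S_t=S_{\ep t}
\end{equation}
preserves {\bf (A)} and turns a solution of \eqref{ADW} into a solution with
$\ep=1$ and energy $\ep E(\ep t)$. We may therefore assume $\ep=1$ in Sections 2
and 3.

Let $(u,K)$ be a solution. By Definition \ref{def:sol} {\bf (i)} and {\bf (ii)},
$u$ is continuous. Hence $\Phi(u)$ is locally bounded below, and {\bf (ii)} shows
that $\Phi(u)$ and $K$ are locally bounded. In particular, $h_z$ is locally
Lipschitz continuous. We write
\[
k=\sqrt{K(0)},\qquad\tau(t)=t-1+e^{-t},\qquad
G(t)=\int_0^te^{-(t-s)}\big(\Phi(u(s))-K(s)\big)\,ds.
\]
By Fubini's theorem,
\begin{equation}\label{intG}
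\int_0^TG(t)\,dt=\int_0^T(1-e^{-(T-t)})\big(\Phi(u(t))-K(t)\big)\,dt.
\end{equation}

\begin{lemma}\label{lem:first}
For $z\in D(\Phi)$ and $0\leq s\leq t$,
\[
h_z(t)-h_z(s)\leq(\tau(t)-\tau(s))\Phi(z)-\int_s^tG(r)\,dr
+k(e^{-s}-e^{-t})\,d(u_0,z).
\]
\end{lemma}

\begin{proof}
By \eqref{EVI2}, for $0<s<t$ outside a null set,
\[
e^th_z'(t)\leq e^sh_z'(s)+\int_s^te^r\big(K(r)+\Phi(z)-\Phi(u(r))\big)\,dr.
\]
We have $|h_z'(s)|\leq d(u(s),z)\sqrt{K(s)}$ for almost every $s$. Moreover,
$\limsup_{s\to0}K(s)\leq K(0)$, because $E(s)\leq E(0)$ and $\Phi$ is lower
semicontinuous. Letting $s\to0$, we find for almost every $t$ that
\[
h_z'(t)\leq ke^{-t}d(u_0,z)+(1-e^{-t})\Phi(z)-G(t).
\]
Since $\tau'(t)=1-e^{-t}$, the lemma follows by integration.
\end{proof}

\begin{lemma}\label{lem:energy}
If $\inf\Phi=0$, then for $z\in D(\Phi)$ and $T>0$,
\[
E(T)\leq\Phi(z)+\frac{d(u_0,z)^2+\frac52E(0)}{\tau(T)}.
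\]
In particular, $E(T)\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
We have $\Phi(u)-K=E-\frac32K$, the energy is nonincreasing, and
$\int_0^\infty K\,dt\leq E(0)$. Hence \eqref{intG} gives
$\int_0^TG\,dt\geq\tau(T)E(T)-\frac32E(0)$. Since $h_z(T)\geq0$,
Lemma \ref{lem:first} on $[0,T]$ yields
\[
\tau(T)\big(E(T)-\Phi(z)\big)\leq\tfrac12d(u_0,z)^2+k\,d(u_0,z)+\tfrac32E(0).
\]
The estimate follows from $k^2\leq2E(0)$. For the last assertion, let
$T\to\infty$ and then take the infimum over $z$.
\end{proof}

\section{The diffusion phenomenon}

The next proposition bounds the distance from the parabolic flow, for all time,
by a quantity concentrated in the initial layer.

\begin{proposition}\label{prop:layer}
Define $q(T)\geq0$ by
\[
q(T)^2=2\int_0^Te^{-t}\big(E(0)-\Phi(u(t))\big)\,dt.
\]
Then for every $T\geq0$,
\begin{gather}
\int_0^Te^{-t}K(t)\,dt\leq q(T)^2,\qquad
\int_0^Te^{-t}d(u(t),u_0)\,dt\leq q(T),\label{q1}\\
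d\big(u(T),S_{\tau(T)}u_0\big)\leq q(T)+2k.\label{q2}
\end{gather}
\end{proposition}

\begin{proof}
Since $E(0)-\Phi(u(t))\geq K(t)/2$, the function $q$ is well defined and
nondecreasing, and the first inequality in \eqref{q1} holds. The second follows
from it, because
\[
\int_0^Te^{-t}d(u(t),u_0)\,dt\leq\int_0^Te^{-t}\int_0^t\sqrt{K(s)}\,ds\,dt
\leq\int_0^Te^{-s}\sqrt{K(s)}\,ds\leq q(T).
\]

Put $v(t)=S_{\tau(t)}u_0$ and $\phi(t)=\frac12d(u(t),v(t))^2$. Let $\eta>0$ and
$\tau_\eta(t)=\tau(t+\eta)-\tau(t)$. By \eqref{EVI} with $x=v(t)$ and $z=u(t)$,
we have $v(t+\eta)\in D(\Phi)$ and
\[
\tfrac12d(u(t),v(t+\eta))^2-\phi(t)
\leq\tau_\eta(t)\big(\Phi(u(t))-\Phi(v(t+\eta))\big).
\]
We add Lemma \ref{lem:first} on $[t,t+\eta]$ with $z=v(t+\eta)$. The terms
containing $\Phi(v(t+\eta))$ cancel, and we get
\[
\phi(t+\eta)-\phi(t)\leq\tau_\eta(t)\Phi(u(t))-\int_t^{t+\eta}G\,dr
+k(e^{-t}-e^{-t-\eta})\,d(u_0,v(t+\eta)).
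\]
Divide by $\eta$, integrate over $(0,T)$ and let $\eta\to0$. As $\phi$ is
continuous and $\phi(0)=0$,
\begin{equation}\label{phi}
\phi(T)\leq\int_0^T\big[(1-e^{-t})\Phi(u(t))-G(t)\big]dt
+k\int_0^Te^{-t}d(u_0,v(t))\,dt.
\end{equation}
By \eqref{intG} and Fubini's theorem, the first integral equals
\begin{align*}
&\int_0^T(e^{-(T-t)}-e^{-t})\Phi(u(t))\,dt+\int_0^T(1-e^{-(T-t)})K(t)\,dt\\
&\qquad=\int_0^Te^{-(T-t)}\Big[\Phi(u(t))+\int_0^tK(s)\,ds\Big]dt
-\int_0^Te^{-t}\Phi(u(t))\,dt.
\end{align*}
The expression in square brackets is at most $E(0)$, and
$\int_0^Te^{-(T-t)}dt=\int_0^Te^{-t}dt$. Thus the first integral in \eqref{phi}
is at most $q(T)^2/2$.

Let $m=\max_{0\leq t\leq T}d(u(t),v(t))$. Then
$d(u_0,v(t))\leq m+d(u_0,u(t))$ on $[0,T]$. Applying \eqref{phi} at a time where
the maximum is attained, and using \eqref{q1}, we obtain
\[
m^2\leq q(T)^2+2k\big(m+q(T)\big).
\]
This means $(m-k)^2\leq(q(T)+k)^2$, which gives \eqref{q2}.
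\end{proof}

Since $0\leq t-\tau(t)\leq1$ and the semigroup is nonexpansive,
\begin{equation}\label{shift}
d(S_{\tau(t)}u_0,S_tu_0)\leq\ell:=\max_{0\leq r\leq1}d(S_ru_0,u_0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By \eqref{scaling} it suffices to treat $\ep=1$. Let
$g=|\nabla\Phi|(u_0)<\infty$. Then
$E(0)-\Phi(u(t))\leq\frac12k^2+g\,d(u(t),u_0)$. By \eqref{q1} this gives
$q(T)^2\leq k^2+2g\,q(T)$, and hence $q(T)\leq k+2g$. Taking $x=z=u_0$ in
\eqref{EVI}, we also find $\ell\leq2g$. Therefore \eqref{q2} and \eqref{shift}
yield $d(u(T),S_Tu_0)\leq3k+4g$, and \eqref{main1} follows.

Next, each of $q(T)$, $k$ and $\ell$ is at most $\sqrt{2(E(0)-\inf\Phi)}$.
For $\ell$ this is again \eqref{EVI} with $x=z=u_0$. Since $4\sqrt2<6$, we obtain
\eqref{main2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
The decay of $E$ is in Lemma \ref{lem:energy}. Put $q=\lim_{T\to\infty}q(T)$.
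Every $r\in[0,1]$ equals $\tau(t)$ for some $t\in[0,2]$. Hence \eqref{q2},
\eqref{q1} and the Cauchy--Schwarz inequality give
\[
\ell\leq q+2k+\int_0^2\sqrt{K}\,dt\leq q+2k+\sqrt{e^2-1}\,q\leq4q+2k.
\]
It follows that $\delta(0)\leq5q+4k$. Since $u(s+\cdot)$ is also a solution, we
have $\delta(s)\leq5q_s+4\sqrt{K(s)}$ for all $s\geq0$, where
\[
q_s^2=\int_0^\infty e^{-t}\Big[2\big(E(s)-E(s+t)\big)+K(s+t)\Big]dt.
\]
For $s_0\geq0$ we have $\int_{s_0}^\infty(E(s)-E(s+t))\,ds\leq tE(s_0)$ and
$\int_{s_0}^\infty K\,ds\leq E(s_0)$. Thus
\begin{equation}\label{L2}
\int_{s_0}^\infty\delta(s)^2\,ds\leq CE(s_0).
\end{equation}
On the other hand, if $r\leq s$, then
\[
d(u(s+t),S_tu(s))\leq d\big(u(s+t),S_{t+s-r}u(r)\big)
+d\big(S_{s-r}u(r),u(s)\big)\leq2\delta(r).
\]
So $\delta(s)^2\leq4\delta(r)^2$. Averaging over $r\in(s/2,s)$ and using
\eqref{L2}, we get $\delta(s)^2\leq CE(s/2)/s$. For $s\geq4$ we have
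$\tau(s/2)\geq s/4$, so \eqref{main3} follows from Lemma \ref{lem:energy}.
For $s\leq4$ it follows from \eqref{main2} applied to $u(s+\cdot)$.
\end{proof}

\section{Darcy's law for the damped Euler equations}

From now on $X=\cP$, $d=W_2$, and $\Phi$ is given by \eqref{internal}.

\subsection{Facts from optimal transport}

For $\mu,\nu\in\cP$, let $\langle\mu,\nu\rangle$ be the maximum of
$\int x\cdot y\,d\pi$ over the measures $\pi$ with marginals $\mu$ and $\nu$. Then
\begin{equation}\label{polar}
W_2(\mu,\nu)^2=M(\mu)-2\langle\mu,\nu\rangle+M(\nu),
\end{equation}
so $\langle\cdot,\cdot\rangle$ is continuous on $\cP\times\cP$. For a convex
function $\varphi$, the distributional Hessian $D^2\varphi$ is a measure with
values in the nonnegative matrices. We write $\nabla^2\varphi$ for the density of
its absolutely continuous part. We use the following known results.

\begin{itemize}
\item[\bf (F1)] (Brenier \cite{Bre}, McCann \cite[Theorem 4.4]{Mc}.)
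If $\mu,\nu\in D(\Phi)$, there is a convex function $\varphi$ such that
$\nabla\varphi$ pushes $\mu$ forward to $\nu$ and
$W_2(\mu,\nu)^2=\int|\nabla\varphi-x|^2\mu\,dx$. Moreover,
$\det\nabla^2\varphi>0$ holds $\mu$-a.e., and
$\int\nu^\gamma dx=\int\mu^\gamma(\det\nabla^2\varphi)^{1-\gamma}dx$.
Since $(s^{1-\gamma}-1)/(\gamma-1)\geq-\log s$, it follows that
\begin{equation}\label{logdet}
\Phi(\nu)-\Phi(\mu)\geq-\int\mu^\gamma\log\det\nabla^2\varphi\,dx.
\end{equation}

\item[\bf (F2)] (\cite[Lemma 8.1.2, Proposition 8.1.8, Theorem 8.3.1]{AGS}.)
Let probability measures $\mu(t)$ solve $\pa_t\mu+\dv(\mu V)=0$ on a compact time
interval, with $\iint|V|^2d\mu\,dt<\infty$. Then $\mu$ has a weakly continuous
representative. If it takes values in $\cP$, then
$W_2(\mu(s),\mu(t))\leq\int_s^t\|V(r)\|_{L^2(\mu(r))}dr$. If $V$ is smooth, then
for each $t_0$ the flow of $V$ starting at time $t_0$ exists on the whole interval
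for $\mu(t_0)$-a.e.\ initial point, and it pushes $\mu(t_0)$ forward to $\mu(t)$.

\item[\bf (F3)] (\cite[Sections 2.4, 10.4 and 11.2]{AGS}.)
The function $\Phi$ is lower semicontinuous and satisfies {\bf (A)}. For
$\mu\in D(\Phi)$, the curve $\sigma(t)=S_t\mu$ solves \eqref{PME}, and its metric
derivative satisfies $\int_0^t|\dot\sigma|^2ds=\Phi(\mu)-\Phi(\sigma(t))$. If
$\mu^\gamma\in W^{1,1}$, then
$|\nabla\Phi|(\mu)^2=\int_{\{\mu>0\}}|\nabla\mu^\gamma|^2/\mu\,dx$.

\item[\bf (F4)] (\cite[Chapter 9]{Va}.)
If $\mu$ is bounded and compactly supported, then $S_t\mu$ has the same barycenter
as $\mu$. By comparison with a Barenblatt solution of larger mass, it is
supported in $\{|x|\leq C_\mu t^\beta\}$ for $t\geq1$.
\end{itemize}

\subsection{Finite energy solutions as solutions of the abstract equation}

Let $(\rho,w)$ be a finite energy solution. Since $\rho w$ is integrable, the
mass is conserved. The continuity equation shows that
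$(\int\min\{|x|,R\}^2\rho\,dx)^{1/2}$ has time derivative at most $\sqrt K$, for
every $R>0$. Hence $\rho(t)\in\cP$, and {\bf (F2)} gives
Definition \ref{def:sol} {\bf (i)}. At the exceptional times in
Definition \ref{def:Euler} we redefine $E$ as its limit from the right along the
other times, and we set $K=\frac2\ep(E-\Phi(\rho))$. This is nonnegative by lower
semicontinuity, and Definition \ref{def:sol} {\bf (ii)} then holds.

We now test the continuity equation with $x$ and $|x|^2$, and the momentum
equation with constant vectors and with $x$. This is justified by inserting
cutoffs $\chi(x/R)$ and using dominated convergence. We obtain
\begin{gather}
\int x\rho(t)\,dx=\int x\rho_0\,dx+\ep(1-e^{-t/\ep})\int\rho_0w_0\,dx,
\label{center}\\
\frac{d}{dt}M(\rho)=2J,\qquad\ep J'+J=\ep K+n\Phi(\rho),\label{virial}
\end{gather}
where $J$ is the continuous representative of $\int x\cdot w\,\rho\,dx$ and
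$n=N(\gamma-1)$. The main step is the following.

\begin{proposition}\label{prop:key}
For every $\nu\in D(\Phi)$, the function $\Lambda(t)=\langle\rho(t),\nu\rangle$
satisfies
\begin{equation}\label{key}
\ep\Lambda''+\Lambda'\geq(n+1)\Phi(\rho)-\Phi(\nu)
\quad\text{in }\mathcal D'(0,\infty).
\end{equation}
\end{proposition}

\begin{proof}
The normalized restrictions of $\nu$ to large balls converge to $\nu$ in $\cP$,
and their values of $\Phi$ converge to $\Phi(\nu)$. So we may assume that $\nu$
has compact support.

\emph{Step 1: mollification.}
Let $\zeta(x)=c\exp(-\sqrt{1+|x|^2})$ and $0\leq\vartheta\in C_0^\infty(-1,1)$
have integral one. Put
$\omega(x,t)=\eta^{-N-1}\zeta(x/\eta)\vartheta(t/\eta)$, where $\eta>0$.
For $t>\eta$ define
\[
r=\omega*\rho,\qquad j=\omega*(\rho w),\qquad
P=\omega*\big(\ep\rho w\otimes w+\rho^\gamma{\rm Id}\big).
\]
These functions are smooth, $r>0$, and
\[
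\pa_tr+\dv j=0,\qquad\ep\pa_tj+j+\dv P=0.
\]
Set $V=j/r$, $\Sigma=P-\ep rV\otimes V$ and
$F=\ep(\pa_tV+V\cdot\nabla V)+V$. Then
\begin{equation}\label{stress}
rF=-\dv\Sigma,\qquad\Sigma\geq r^\gamma\,{\rm Id}.
\end{equation}
Indeed, $\omega*(\rho w\otimes w)\geq j\otimes j/r$ by the Cauchy--Schwarz
inequality, and $\omega*\rho^\gamma\geq r^\gamma$ by Jensen's inequality.

Since $|\nabla\zeta|\leq\zeta$, we have $|\nabla r|\leq Cr$,
$|j|+|\nabla j|\leq C(r\tr P)^{1/2}$ and $|P|+|\nabla P|\leq C\tr P$, with $C$
depending on $\eta$ and $\ep$. Therefore
\[
|\Sigma|+|\nabla\Sigma|+r|F|+r^\gamma\leq C\tr P,\qquad r|V|\leq C(r+\tr P).
\]
Let $I\subset(\eta,\infty)$ be a compact interval. Because $\vartheta$ is bounded,
$(1+|x|^2)r+\tr P$ is dominated for all $t\in I$ by one integrable function of
$x$. By dominated convergence, $r(t)$ is continuous in $\cP$, and the quantities
$\int r|V|\,dx$, $\int r|F|\,dx$ and $\Phi(r)$ are continuous in $t$.

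\emph{Step 2: a smooth function touching from below.}
Put $\Lambda_\eta(t)=\langle r(t),\nu\rangle$, and fix $t_0$ in the interior of
$I$. Let $Y(x,t)$ be the flow of $V$ with $Y(x,t_0)=x$, given by {\bf (F2)}. Then
\[
\pa_tY=V(Y,t),\qquad\ep\pa_t^2Y+\pa_tY=F(Y,t).
\]
The right-hand sides are continuous in $t$ for almost every $x$. Their norms in
$L^1(r(t_0)dx)$ are $\int r|V|\,dx$ and $\int r|F|\,dx$, which are continuous
too. By Scheff\'e's lemma they are continuous with values in $L^1(r(t_0)dx)$.
Hence $Y\in C^2(I;L^1(r(t_0)dx))$.

Let $\nabla\varphi$ be the map in {\bf (F1)} from $r(t_0)$ to $\nu$. Since $r>0$
and $\nu$ has compact support, $\varphi$ is finite on $\R^N$ and $\nabla\varphi$
is bounded. The function
\[
\lambda(t)=\int Y(x,t)\cdot\nabla\varphi(x)\,r(x,t_0)\,dx
\]
is thus of class $C^2$. It satisfies $\lambda\leq\Lambda_\eta$ on $I$, with
equality at $t_0$. By \eqref{stress}, at $t=t_0$,
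\[
\ep\lambda''+\lambda'=-\int\dv\Sigma\cdot\nabla\varphi\,dx
=\int\Sigma:d(D^2\varphi)\geq\int r^\gamma\tr\nabla^2\varphi\,dx.
\]
The integration by parts is justified by increasing cutoffs, since $\Sigma$ is
smooth and belongs to $W^{1,1}$, $\nabla\varphi$ is bounded, and
$\Sigma:D^2\varphi$ is a nonnegative measure. Using
$\tr\nabla^2\varphi\geq N+\log\det\nabla^2\varphi$ and \eqref{logdet}, we conclude
that
\[
\ep\lambda''(t_0)+\lambda'(t_0)\geq f_\eta(t_0),\qquad
f_\eta(t):=(n+1)\Phi(r(t))-\Phi(\nu).
\]

\emph{Step 3: conclusion.}
Choose $\psi\in C^2(\eta,\infty)$ with $\ep\psi''+\psi'=f_\eta$. In the variable
$\theta=e^{-t/\ep}$ we have $\ep\pa_t^2+\pa_t=\ep^{-1}\theta^2\pa_\theta^2$.
By Step 2, the continuous function $\Lambda_\eta-\psi$ of $\theta$ is touched from
below at every point by a $C^2$ function whose second derivative there is
nonnegative. Such a function is convex: after adding $c\theta^2$ with $c>0$ and
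any affine function, it has no interior maximum. Hence
$\ep\Lambda_\eta''+\Lambda_\eta'\geq f_\eta$ in $\mathcal D'(\eta,\infty)$.

Finally, by the convexity of $W_2^2$ under mixtures,
\[
W_2(r(t),\rho(t))\leq\eta\sqrt{M(\zeta)}+\sup_{|s-t|\leq\eta}W_2(\rho(s),\rho(t)).
\]
So $\Lambda_\eta\to\Lambda$ locally uniformly as $\eta\to0$, and
$\liminf_{\eta\to0}\Phi(r(t))\geq\Phi(\rho(t))$. Fatou's lemma gives \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
By \eqref{polar}, \eqref{virial} and \eqref{key}, the function
$h_\nu=\frac12M(\rho)-\Lambda+\frac12M(\nu)$ satisfies
\[
\ep h_\nu''+h_\nu'\leq\ep K+n\Phi(\rho)-(n+1)\Phi(\rho)+\Phi(\nu).
\]
This is \eqref{EVI2}. The two estimates follow from Theorem \ref{thm:1} and
{\bf (F3)}.

For the last assertion, put $\sigma(t)=S_t\rho_0$. We have just shown that
$\rho_\ep\to\sigma$ in $\cP$, uniformly in time. The integral of the squared
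metric derivative is lower semicontinuous under this convergence, so
\[
\liminf_{\ep\to0}\int_0^tK_\ep\,ds\geq\int_0^t|\dot\sigma|^2ds
=\Phi(\rho_0)-\Phi(\sigma(t)).
\]
The energy inequality then gives
$\limsup_{\ep\to0}\Phi(\rho_\ep(t))\leq\Phi(\sigma(t))$. Thus $\rho_\ep(t)$
converges weakly in $L^\gamma$ with convergence of the norms, and therefore
strongly.
\end{proof}

\section{Second order asymptotic expansion}

In this section $\ep=1$.

\subsection{Estimates around the Barenblatt profile}

By \eqref{Bar}, $b\in W^{1,1}(\R^N)$, $b^\gamma\in C^1_0(\R^N)$ and
$\nabla b^\gamma=-\beta yb$. As in \cite{CT,Ot}, we use the relative entropy
\[
\cH_t(\mu)=\Phi(\mu)-\Phi(B(t))+\frac{\beta}{2t}\big(M(\mu)-M(B(t))\big).
\]
If $\tilde\mu(y)=t^{N\beta}\mu(t^\beta y)$, then $n\beta=1-2\beta$ implies
\begin{equation}\label{Hscale}
\cH_t(\mu)=t^{2\beta-1}\cH_1(\tilde\mu),\qquad
W_2(\mu,B(t))=t^\beta W_2(\tilde\mu,b).
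\end{equation}
The first lemma is an inequality of the well-known Csisz\'ar--Kullback type.

\begin{lemma}\label{lem:CK}
For $\mu\in D(\Phi)$ one has $\|\mu-b\|_{L^1}^2\leq C\cH_1(\mu)$.
\end{lemma}

\begin{proof}
Let $U(s)=s^\gamma/(\gamma-1)$. By \eqref{Bar} and the equality of the masses,
\[
\cH_1(\mu)=\int\big[U(\mu)-U(b)-U'(b)(\mu-b)\big]dy
+\frac\beta2\int(|y|^2-L^2)_+\,\mu\,dy.
\]
Both integrands are nonnegative. Where $\mu<b$, the first is at least
$cb^{\gamma-2}(b-\mu)^2$, by homogeneity. Hence
\[
\|\mu-b\|_{L^1}^2=4\Big(\int(b-\mu)_+\,dy\Big)^2
\leq C\cH_1(\mu)\int_{|y|<L}b^{2-\gamma}dy.
\]
The last integral is finite because $\frac{2-\gamma}{\gamma-1}>-1$.
\end{proof}

The next lemma improves the inequality $\cH_1\geq\frac\beta2W_2^2$ of \cite{Ot}
for centered measures. The method of bounding the remainder by a Cheeger
inequality is borrowed from the study of log-concave measures; see
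Cordero-Erausquin \cite{CE}.

\begin{lemma}\label{lem:Tal}
For every $R>0$ there is $c_R>0$ with the following property. If $\mu\in D(\Phi)$
is supported in $\{|y|\leq R\}$ and has barycenter $0$, then
\[
\cH_1(\mu)\geq\frac{\beta+c_R}{2}W_2(\mu,b)^2.
\]
\end{lemma}

\begin{proof}
We first show that every bounded $f\in BV_{\rm loc}(\R^N)$ satisfies
\begin{equation}\label{Cheeger}
\inf_{\alpha\in\R}\int|f-\alpha|\,b\,dy\leq C\int b^\gamma\,d|Df|.
\end{equation}
Integrating $\dv(yb^\gamma)=Nb^\gamma-\beta|y|^2b$ against $|f-\alpha|$, we get
\[
\int\big(\beta|y|^2-Nb^{\gamma-1}\big)|f-\alpha|\,b\,dy\leq L\int b^\gamma\,d|Df|.
\]
The factor in parentheses has a positive lower bound on $\{L'\leq|y|\leq L\}$ for
some $L'<L$. On $\{|y|<L'\}$ the function $b$ has a positive lower bound. Taking
for $\alpha$ the mean of $f$ on this ball, and using Poincar\'e's inequality
there, we obtain \eqref{Cheeger}.

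Let $\nabla\varphi$ be the map in {\bf (F1)} from $b$ to $\mu$. Since
$|\nabla\varphi|\leq R$ a.e.\ on $\{|y|<L\}$, we may take $\varphi$ convex and
$R$-Lipschitz on $\R^N$. Put $\xi=\nabla\varphi-y$, so that
$\int\xi\,b\,dy=0$ and $\int|\xi|^2b\,dy=W_2(\mu,b)^2$. Write
$D\xi=\nabla\xi\,dy+D^s\xi$, where the singular part $D^s\xi$ is nonnegative as a
matrix. Then
\[
Q:=\cH_1(\mu)-\frac\beta2W_2(\mu,b)^2
=\Phi(\mu)-\Phi(b)+\beta\int y\cdot\xi\,b\,dy
=\Phi(\mu)-\Phi(b)+\int b^\gamma\,d(\tr D\xi).
\]
Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $\nabla^2\varphi$. By
\eqref{logdet},
\begin{align}
Q&\geq\int b^\gamma\sum_{i=1}^N(\lambda_i-1-\log\lambda_i)\,dy
+\int b^\gamma\,d(\tr D^s\xi)\notag\\
&\geq c\int b^\gamma\min\{|\nabla\xi|,|\nabla\xi|^2\}\,dy
+\int b^\gamma\,d|D^s\xi|.\label{Q}
\end{align}
Fix $i$, and let $g$ be $\xi_i$ minus a median of $\xi_i$ with respect to $b\,dy$.
Then $|g|\leq2(R+L)$ on the support of $b$. Since $0$ is a median of $f=g|g|$, the
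infimum in \eqref{Cheeger} is attained at $\alpha=0$. The chain rule in $BV$ gives
\[
\int g^2b\,dy\leq C\int b^\gamma|g||\nabla\xi|\,dy+C_R\int b^\gamma\,d|D^s\xi|
\leq\frac12\int g^2b\,dy+C_RQ.
\]
In the last step we used \eqref{Q}, together with Young's inequality where
$|\nabla\xi|\leq1$ and the bound on $g$ where $|\nabla\xi|>1$. As $\xi_i$ has mean
zero, $\int\xi_i^2b\,dy\leq\int g^2b\,dy\leq2C_RQ$. Summing over $i$ proves the
lemma.
\end{proof}

The improvement of convergence for \eqref{PME} by centering is known in other
forms; see \cite{CDT} for $N=1$ and \cite{Se} for solutions near the profile.
We need the following version.

\begin{lemma}\label{lem:PME}
If $\mu\in\cP$ has barycenter $x_\mu$, then
$W_2(S_t\mu,B(\cdot-x_\mu,t))\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Both $S_t$ and the barycenter are nonexpansive on $\cP$. By density and
translation, we may assume that $\mu$ is bounded and compactly supported and that
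$x_\mu=0$. For fixed $\nu\in\cP$ we have
$\langle\nu,B(t)\rangle=t^\beta\langle\nu,b\rangle$, so \eqref{polar} gives
\[
\frac{d}{dt}\,\frac12W_2(\nu,B(t))^2
=\frac{\beta}{2t}\Big(W_2(\nu,B(t))^2+M(B(t))-M(\nu)\Big).
\]
Let $h(t)=\frac12W_2(S_t\mu,B(t))^2$. By \eqref{EVI},
\[
h(t+\eta)\leq\tfrac12W_2(S_t\mu,B(t+\eta))^2
+\eta\big(\Phi(B(t+\eta))-\Phi(S_{t+\eta}\mu)\big).
\]
Since $\Phi$ is lower semicontinuous, the upper right derivative of $h$ is at most
$\frac\beta th(t)-\cH_t(S_t\mu)$. By {\bf (F4)}, \eqref{Hscale} and
Lemma \ref{lem:Tal}, this is at most $-ch(t)/t$ for $t\geq1$, with some $c>0$.
As $h$ is continuous, $h(t)\leq h(1)t^{-c}$.
\end{proof}

\subsection{Proof of the second order asymptotic expansion}

Let $(\rho,w)$ be as in Theorem \ref{thm:4}. After a translation we may assume
that $x_*=0$. Put
\[
h(t)=\tfrac12W_2(\rho(t),B(t))^2.
\]

\begin{lemma}\label{lem:W2}
One has $h(t)\to0$ as $t\to\infty$.
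\end{lemma}

\begin{proof}
Let $x_s$ be the barycenter of $\rho(s)$. Then
\[
W_2(\rho(s+t),B(s+t))\leq\delta(s)+W_2\big(S_t\rho(s),B(\cdot-x_s,t)\big)
+|x_s|+\big((s+t)^\beta-t^\beta\big)\sqrt{M(b)}.
\]
By Lemma \ref{lem:PME}, $\limsup_{t\to\infty}\sqrt{2h(t)}\leq\delta(s)+|x_s|$ for
every $s$. Since $\inf\Phi=0$, Theorems \ref{thm:2} and \ref{thm:3} give
$\delta(s)\to0$ as $s\to\infty$. By \eqref{center}, $x_s\to x_*=0$.
\end{proof}

To pass from $W_2$ to $L^1$, we compare $w$ with the Darcy velocity $\beta x/t$
of $B$. We abbreviate $M=M(\rho(t))$, $\cH=\cH_t(\rho(t))$ and $a=\beta/t$, and we
set
\[
K_*=K-2aJ+a^2M,\qquad\cE=\tfrac12K_*+\cH.
\]
For almost every $t$ we have $K_*=\int\rho|w-ax|^2dx\geq0$. By
Lemma \ref{lem:CK}, $\cH\geq0$. By Lemma \ref{lem:W2}, $h$ is bounded and
$M\leq Ct^{2\beta}$ for $t\geq1$. Constants may now depend on the solution.

\begin{lemma}\label{lem:two}
One has
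\begin{gather}
\cE(t)+\frac12\int_s^tK_*\,dr\leq\cE(s)+Cs^{-2},\qquad1\leq s\leq t,
\label{rel1}\\
h''+(1-2a)h'+\cH\leq K_*+ah+Ct^{\beta-2}
\quad\text{in }\mathcal D'(1,\infty).\label{rel2}
\end{gather}
\end{lemma}

\begin{proof}
With $c_0=\Phi(b)+\frac\beta2M(b)$ we can write
\[
\cE=E-aJ+\tfrac12(a+a^2)M-c_0t^{-n\beta}.
\]
All terms except $E$ are locally Lipschitz continuous. The energy inequality,
\eqref{virial} and $a'=-(n+2)a^2$ give, in integrated form,
\begin{align*}
\cE'&\leq-(1+a)K+(2a+a^2-a')J+\big(\tfrac12a'+aa'\big)M
-na\big(\Phi(\rho)-c_0t^{-n\beta}\big)\\
&=-(1+a)K_*-na\cH+(n+1)a^2(J-aM).
\end{align*}
Here $|J-aM|=|\int x\cdot(w-ax)\rho\,dx|\leq\sqrt{MK_*}$. Hence the right-hand
side is at most $-\frac12K_*+Ct^{2\beta-4}$. Since $2\beta<1$, \eqref{rel1}
follows.

Next let $\Lambda(t)=\langle\rho(t),b\rangle$. We apply
Proposition \ref{prop:key} to the dilations of $b$. For every constant
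$\alpha>0$,
\[
\alpha(\Lambda''+\Lambda')\geq(n+1)\Phi(\rho)-\alpha^{-n}\Phi(b).
\]
So $\Lambda''+\Lambda'$ is a Radon measure with nonnegative singular part. Its
density satisfies this inequality almost everywhere for all rational $\alpha$
simultaneously, hence for all $\alpha$. We may therefore take
$\alpha=R(t):=t^\beta$, which gives
\begin{equation}\label{keyR}
R(\Lambda''+\Lambda')\geq(n+1)\Phi(\rho)-\Phi(B).
\end{equation}
Put $M_B=M(B(t))=R^2M(b)$ and $Z=M_B-R\Lambda$. Then
$h=\frac12M-R\Lambda+\frac12M_B$ and $Z=h+\frac12(M_B-M)$. Since $R'=aR$,
\[
h'=J-R\Lambda'+aZ,\qquad
h''=J'-R\Lambda''-2aR\Lambda'+\frac{R''}{R}Z+a^2M_B.
\]
We add these identities and use \eqref{virial} and \eqref{keyR}. In the term
$-2aR\Lambda'$ we substitute $R\Lambda'=J+aZ-h'$. The result is
\begin{align*}
h''+(1-2a)h'&\leq\big[\Phi(B)-\Phi(\rho)+aZ\big]
+\big[K-2aJ-2a^2Z+a^2M_B\big]+\frac{R''}{R}Z\\
&=[ah-\cH]+[K_*-2a^2h]+\frac{R''}{R}Z.
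\end{align*}
If $\pi$ is an optimal plan between $\rho(t)$ and $B(t)$, then
$Z=\int(y-x)\cdot y\,d\pi$. Hence $|Z|\leq\sqrt{2hM_B}\leq Ct^\beta$. Since
$|R''/R|\leq t^{-2}$, we obtain \eqref{rel2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
Assertion \eqref{B1} is Lemma \ref{lem:W2}. Since $\cE\geq0$ almost everywhere,
\eqref{rel1} shows that $K_*\in L^1(1,\infty)$. Choose $\chi\in C_0^\infty(1,4)$
with $0\leq\chi\leq1$ and $\chi=1$ on $[2,3]$. Testing \eqref{rel2} with
$\chi(t/T)$ for $T\geq1$, we get
\[
\int_{2T}^{3T}\cH\,dt\leq\int_T^{4T}K_*\,dt+C\max_{[T,4T]}h+CT^{\beta-1}.
\]
The right-hand side tends to $0$ as $T\to\infty$, and hence so does
$\int_{2T}^{3T}\cE\,dt$. Averaging \eqref{rel1} over $s\in(2T,3T)$, with $t=3T$,
gives
\[
\limsup_{t\to\infty}\,t\,\cE(t)\leq0.
\]
Inserting this in \eqref{rel1} proves \eqref{B3}.

We have $0\leq\cH\leq\cE$ almost everywhere, and $\cH$ is lower semicontinuous in
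$t$. Therefore $\cH=o(t^{-1})$ along all $t\to\infty$. By \eqref{Hscale} and
Lemma \ref{lem:CK},
\[
\|\rho(t)-B(t)\|_{L^1}^2\leq Ct^{1-2\beta}\cH=o(t^{-2\beta}).
\]
In the original coordinates this reads
$\|\rho(t)-B(\cdot-x_*,t)\|_{L^1}=o(t^{-\beta})$. Finally, $b\in W^{1,1}$ implies
\[
\|B(\cdot-x_*,t)-B(t)+x_*\cdot\nabla B(t)\|_{L^1}
=\|b(\cdot-t^{-\beta}x_*)-b+t^{-\beta}x_*\cdot\nabla b\|_{L^1}=o(t^{-\beta}).
\]
This proves \eqref{B2}. The last assertion of the theorem follows, since
$\|x_*\cdot\nabla B(t)\|_{L^1}=t^{-\beta}\|x_*\cdot\nabla b\|_{L^1}$.
\end{proof}

\end{document}
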